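\documentclass[11pt]{amsart}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[centering,margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BN}{\mathbb N}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BP}{\mathbb P}
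\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BE}{\mathbb E}
\newcommand{\CO}{\mathcal O}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CI}{\mathcal I}
\newcommand{\CM}{\mathcal M}
\newcommand{\CA}{\mathcal A}
\newcommand{\CU}{\mathcal U}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fW}{\mathfrak W}
\newcommand{\bx}{\mathbf x}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\Zp}{Z_{\mathrm{pert}}}
\newcommand{\Zi}{Z_{\mathrm{inst}}}
\newcommand{\rsum}{\sum\nolimits^{\mathrm{reg}}}
\newcommand{\oZ}{\mathring Z}

\begin{document}

\title{Q-Systems, Stable Pairs, and Instantons of Types $D$ and $E$}
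\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric engineering conjecture for pure five-dimensional gauge theory in types $D$ and $E$. That is, the $K$-theoretic stable pair partition function of the Calabi-Yau threefold fibered over $\BP^1$ in resolved Kleinian singularities equals the Nekrasov partition function of the corresponding group, in all degrees and for both equivariant parameters. These threefolds are not toric, and in place of the topological vertex we use the quiver of the affine $Q$-system. Every moduli space of stable pairs on the threefold is a critical locus in a space of framed representations of this quiver. Wall-crossing then expresses its invariants through the infinite-time limit of the quantum $Q$-system, and we identify this limit with the instanton partition function. The same argument gives a refined crepant resolution correspondence for the associated orbifolds of the conifold.
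\end{abstract}

\maketitle

\section{Introduction}

Geometric engineering predicts that counting curves on a Calabi-Yau threefold fibered over $\BP^1$ in $ADE$ surfaces is equivalent to counting instantons for the corresponding simple group \cite{KKV,Nek}. In type $A$ the threefold is toric and both counts reduce to sums over partitions. The unrefined identity was obtained this way in \cite{IKP}. The refined one, for the $K$-theoretic stable pair invariants of Nekrasov and Okounkov \cite{NO}, is \cite[Theorem D]{HS}, which builds on \cite{Taki,Arb}. In types $D$ and $E$ the threefold is not toric, and there is no analogue of the Gieseker resolution of the instanton moduli space. These geometries have been studied through gluing rules proposed on physical grounds \cite{HO} and through large $N$ duality \cite{BB}, but to our knowledge the prediction has remained open. The purpose of this paper is to prove it.

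Let $G$ be a simply-connected simple group of type $D_r$ or $E_r$, with positive roots $\Delta_+$ and Coxeter number $h$, and let $\Ga\subset SL_2$ be the corresponding finite subgroup. It acts on the fibers of the resolved conifold $Y=\CO_{\BP^1}(-1)^{\oplus2}$, and the threefold in question is the fiberwise minimal resolution $X$ of $Y/\Ga$. Let $\PT$ be the generating series of its $K$-theoretic stable pair invariants. We write $\La$ for the variable recording degree over $\BP^1$, $Q_1,\dots,Q_r$ for the other K\"ahler variables, $q$ for the variable recording Euler characteristic, and $t$ for the refinement. The numerical invariants of \cite{PT} are recovered at $t=-1$.

On the other side, let $\CM_n$ be the moduli space of framed $G$-bundles on $\BA^2$ of instanton number $n$. Its regular functions are those of the normalized Uhlenbeck space. The instanton partition function is
\[
\Zi\coloneqq\sum_{n\ge0}\La^n(q_1q_2)^{nh/2}\ch\BC[\CM_n].
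\]
Here $q_1,q_2$ are the characters of the coordinates on $\BA^2$, and $Q_1,\dots,Q_r$ now denote the simple roots of $G$.

\begin{thm*}\emph{(\ref{thm:main})}
With $q_1=tq$ and $q_2=tq^{-1}$ we have $\PT=\Zp\,\Zi$, where
\[
\Zp=\prod_{\al\in\Delta_+}\prod_{a,b\ge0}\frac1{(1-q_1^{a}q_2^{-b-1}Q^\al)(1-q_1^{a+1}q_2^{-b}Q^\al)}.
\]
More precisely, the coefficient of $\La^n$ in $\PT/\Zp$ is the expansion of a rational function, and this function is the coefficient of $\La^n$ in $\Zi$.
\end{thm*}

The two sides are connected by the affine $Q$-system. Williams \cite{Wil} studies the seed with exchange matrix $B_C=\left(\begin{smallmatrix}0&C^t\\-C^t&0\end{smallmatrix}\right)$ for an arbitrary Cartan matrix $C$. He identifies its periodic mutation sequence with a factorization mapping, proves this mapping is integrable in affine type, and notes that in finite type $B_C$ is the BPS quiver of a four-dimensional gauge theory. When $C$ is the affine Cartan matrix of $G$, the same quiver describes $\Ga$-equivariant sheaves on $Y$. Our first step is to show that it also describes the stable pairs on $X$.

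\begin{thm*}\emph{(\ref{thm:pairs})}
Every moduli space of stable pairs on $X$ is the critical locus of a potential on a smooth moduli space of framed representations of the quiver of $B_C$, compatibly with virtual tangent classes.
\end{thm*}

For small resolutions such descriptions are due to Nagao and Nakajima \cite{NN}. The threefold $X$ contains compact surfaces, and a stable pair on it need not define a stable representation. We correct this by adding a large compact divisor to the pair. The corresponding statement for Hilbert schemes of surfaces is due to Kuznetsov \cite{Kuz}, and the chambers involved are analogous to those of \cite{BCR}.

Iterating the quantum $Q$-system amounts to conjugating by a product $\BE_N\cdots\BE_1$ of quantum dilogarithms. The expansion of an initial cluster variable stabilizes as $N\to\infty$, as observed for toric quivers in \cite{EF}. We determine the relevant part of the limit.

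\begin{thm*}\emph{(\ref{thm:wall}, \ref{thm:main})}
Let $S$ be the stable limit under the quantum affine $Q$-system of the cluster variable at the affine node. For the imaginary root $n\de$, the component $S_{n\de}$ of $S$ is the coefficient of $\La^n$ in $\Zi$. It is also the generating series of $K$-theoretic stable pair invariants of the orbifold $[Y/\Ga]$ with rank vector $n\de$.
\end{thm*}

Thus the orbifold series and $\PT/\Zp$ are different expansions of the same rational functions. To identify them we show that $S$ is a regularized form of the monopole formula of \cite{CHZ}. Nakajima obtained this formula as a motivic count of bundles on $\BP^1$ with no stability condition \cite{Nak}; for related work on stable quasimaps see \cite{BFK,Liu}. The regularized formula has an affine Weyl group symmetry, which removes the auxiliary divisor and accounts for $\Zp$. Finally, the monopole formula for $n\de$ was predicted to compute $\ch\BC[\CM_n]$ \cite{CHZ,CFHM}. We deduce this from the work of Braverman, Finkelberg and Nakajima on unframed quivers \cite{BFN2}, without their normality hypothesis. We do not treat nonsimply-laced groups or theories with matter.

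\section{Stable Pairs and the $Q$-System Quiver}

\subsection{$K$-theoretic Invariants}

We begin with the invariants to be computed, and reduce them to Hodge theory in the case of a critical locus. Throughout $T=\BC^*$.

\begin{defn}\label{def:inv}
\textbf{($K$-theoretic Invariants)} Let $P$ be a projective $T$-scheme with an equivariant perfect obstruction theory such that $T^\vir=-\ka(T^\vir)^\vee$, where $\ka$ generates the character group of $T$. Following \cite{NO} we set
\[
\langle P\rangle\coloneqq\chi(P,\CO^\vir\otimes K_\vir^{1/2}),
\]
regarded as a Laurent polynomial in $t\coloneqq-\ka^{1/2}$.
\end{defn}

By virtual Riemann-Roch \cite{FaG}, $\langle P\rangle$ is the equivariant integral of $\hat A(T^\vir)$ over $[P]^\vir$. It is therefore independent of the square root, and at $t=-1$ it is the degree of $[P]^\vir$. By Siebert's formula for the virtual class \cite{Sie}, it depends only on the $T$-scheme $P$ and the equivariant $K$-theory class $T^\vir$.

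For a variety $Z$ let $\chi_y(Z)=\sum(-1)^iy^p\dim\mathrm{gr}_F^pH^i_c(Z)$, so that $\chi_y(\BA^1)=y$. The following is a case of the agreement between $K$-theoretic and motivic invariants anticipated in \cite{NO}. Limits like those in its proof were studied in \cite{Web}.

\begin{prop}\label{prop:hodge}
Let $A$ be a smooth $T$-variety of dimension $a$, with a projective equivariant map to a vector space whose coordinates have positive degrees. Let $W$ be a function of degree one on $A$ with projective critical locus, and put $A_c=W^{-1}(c)$. Then
\[
\langle\Crit W\rangle=t^{-a}\bigl(\chi_y(A_0)-\chi_y(A_1)\bigr)\big|_{y=t^2}.
\]
\end{prop}

\begin{proof}
Let $\tau=\ka^{-1}$ be the character of the function $W$. We use the equivariant motivic Chern class $mC$ \cite{AMSS}. It is additive, commutes with proper pushforward and open restriction, and we normalize it to be $\sum(-y)^p\Omega^p$ on a smooth variety. For a $T$-variety $Z$ projective over the given vector space, let $f_Z(\tau,y)\in\BQ(\tau)[y]$ be the character of $\chi(Z,mC(Z))$. The Koszul resolution of $\CO^\vir$ gives $\langle\Crit W\rangle=t^{-a}f_A(y^{-1},y)$ at $y=t^2$.

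Let $Z^{\mathrm{core}}$ be the fiber of $Z$ over the origin. We claim that $f_Z$ tends to $\chi_y(Z)$ as $\tau\to\infty$ and to $\chi_y(Z^{\mathrm{core}})$ as $\tau\to0$. Suppose $Z$ is smooth. In the localization formula, a conormal direction of weight $k$ contributes a factor tending to $y$ when $\tau^k\to\infty$ and to $1$ when $\tau^k\to0$. The claim then follows from the Bia{\l}ynicki-Birula decompositions of $Z$ into attracting sets and of $Z^{\mathrm{core}}$ into repelling sets. The general case follows by equivariant resolution and additivity.

Away from $\Crit W$ the hypersurface $A_0$ is smooth with conormal bundle $\tau$. The class $(1-\tau)\,mC(A)-(1-y\tau)\,mC(A_0)$ therefore vanishes there, so it is pushed forward from the projective scheme $\Crit W$. Hence
\[
g\coloneqq(1-\tau)f_A-(1-y\tau)f_{A_0}
\]
is a Laurent polynomial in $\tau$. It tends to $0$ as $\tau\to0$, since $A^{\mathrm{core}}\subset A_0$. Its behavior at infinity then forces $g=\tau(y\chi_y(A_0)-\chi_y(A))$. Now set $\tau=y^{-1}$, and use $\chi_y(A)=\chi_y(A_0)+(y-1)\chi_y(A_1)$, which holds because $A\smallsetminus A_0\cong T\times A_1$.
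\end{proof}

\subsection{The McKay Correspondence}

Let $I=\{0,\dots,r\}$ index the irreducible representations $\rho_i$ of $\Ga$, with $\rho_0$ trivial. We write $i\sim j$ for adjacency in the affine Dynkin diagram, $\al_i$ for the basis of $\BZ^I$, and $(\ ,\ )$ for the form given by the affine Cartan matrix $C$. The minimal imaginary root $\de$ has coordinates $\de_i=\dim\rho_i$, and the weight $\La_0$ satisfies $(\La_0,e)=e_0$ for $e\in\BZ^I$. We put
\[
|e|=\sum_{i\in I}e_i,\qquad \hgt e=\sum_{i\ge1}(e_i-\de_ie_0).
\]
Note that $|\de|=h$ is even.

Let $U=\BC^2$, so $Y$ is the total space of $U\otimes\CO(-1)$. An equivariant sheaf $E$ on $Y$ with proper support pushes forward to a coherent sheaf $\bigoplus\rho_i\otimes E_i$ on $\BP^1$. The \emph{class} of $E$ is the pair $(m,e)$, where $m_i$ is the rank of $E_i$ and $e_i=\chi(E_i)$. We write $\hgt E$ for $\hgt e$.

The resolution $\pi\colon X\to Y/\Ga$ is a bundle over $\BP^1$ with fiber the minimal resolution $\Sigma$ of $U/\Ga$. Its proper curves and surfaces all lie in the exceptional divisors $D_1,\dots,D_r$. The tautological bundle $R=\bigoplus\rho_i\otimes R_i$ is globally generated, $R_0=\CO_X$, and $R_i$ has degree $1$ on the ruling of $D_i$ and degree $0$ on the other rulings. By \cite{KV,BKR}, the functor $\Phi=\mathbf R\pi_*(R\otimes-)$ is an equivalence from $D^b(X)$ to $D^b_\Ga(Y)$ with $\Phi(\CO_X)=\CO_Y$.

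The fibers of $\pi$ have dimension at most one, so $\Phi$ takes sheaves to complexes in degrees $0$ and $1$. We will use three consequences. First, $\Phi$ takes quotients of $\CO_X$ and zero-dimensional sheaves to sheaves. Second, if $E=\Phi(\CE)$ is a sheaf, then $\CE$ lies in degrees $-1$ and $0$, and there is an exact sequence of sheaves
\begin{equation}\label{eq:perverse}
0\to\Phi(\CH^{-1}(\CE)[1])\to E\to\Phi(\CH^0(\CE))\to0.
\end{equation}
Here $\CH^{-1}(\CE)$ has no zero-dimensional subsheaves. Third, if $E$ is zero-dimensional, Riemann-Roch gives
\begin{equation}\label{eq:height}
\hgt E=\operatorname{mult}\CH^0(\CE)-\operatorname{mult}\CH^{-1}(\CE),
\end{equation}
where $\operatorname{mult}$ counts with multiplicity the curves in the support of a sheaf.

\begin{defn}
\textbf{(Stable Pairs)} A stable pair is a pure one-dimensional sheaf $F$ with proper support, together with a section whose cokernel is zero-dimensional \cite{PT}. If $F$ is a sheaf on $X$ of degree $n$ over $\BP^1$, then $\Phi(F)$ has class $(n\de,e)$, where
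\[
e=\be+\chi(F)\de,\qquad \be=\sum_{i\ge1}(c_1(R_i)\cdot[F])\,\al_i.
\]
Let $P_{n,e}$ be the projective moduli space of such pairs. The torus $T=\BC^*/\pm1$ acts on it by scaling $U$, and we set
\[
\PT\coloneqq\sum_{n,e}\langle P_{n,e}\rangle\La^nz^e,\qquad z^e=\prod_iz_i^{e_i}=Q^\be q^{\chi(F)},
\]
where $Q_i=z_i$ for $i\ge1$ and $q=z^\de$.
\end{defn}

We will also need the formula
\begin{equation}\label{eq:DF}
D_i\cdot[F]=-(\al_i,e).
\end{equation}
To see this, note that the tautological Koszul complex $R_i\to\bigoplus_{j\sim i}R_j(-1)\to R_i(-2)$ is exact off the exceptional divisors. Thus $\sum_jC_{ij}c_1(R_j)$ is a combination of these divisors, and its degrees on their rulings show that it is $-D_i$.

\subsection{The Quiver}

Let $\sQ$ be the quiver with vertices $i$ and $i'$ for $i\in I$, two arrows $a_1,a_2\colon i'\to i$ for each $i$, and an arrow $i\to j'$ whenever $i\sim j$. Its exchange matrix is $B_C$. Orient the Dynkin diagram so that each node is a source or a sink. For an edge $i\to j$, call the corresponding arrows $b\colon i\to j'$ and $b^*\colon j\to i'$, and set
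\[
W=\sum_{i\to j}\operatorname{tr}(ba_1b^*a_2-ba_2b^*a_1).
\]
The Jacobian algebra $J$ of $W$ is Morita equivalent to the crossed product of $\Ga$ with the endomorphism algebra of the tilting bundle $\CO_Y\oplus\CO_Y(1)$ \cite{VdB}. So $D^b(J\text{-mod})$ is the category of properly supported objects of $D^b_\Ga(Y)$, where $E$ corresponds to
\[
V_i=\mathbf R\Ga(\BP^1,E_i),\qquad V_{i'}=\mathbf R\Ga(\BP^1,E_i(-1)).
\]
Accordingly we write dimension vectors as $d=(m,e)$, with $\dim V_i=e_i$ and $\dim V_{i'}=e_i-m_i$. The antisymmetrization of the Euler form $\chi_\sQ$ is then
\begin{equation}\label{eq:pairing}
\langle(m,e),(\tilde m,\tilde e)\rangle=(m,\tilde e)-(\tilde m,e).
\end{equation}

\begin{defn}
\textbf{(Framed Representations)} A framed representation is a representation $V$ of $\sQ$ together with a vector $s\in V_0$. Consider the functions
\[
\zeta_X(m,e)=(-|m|,-\hgt e,e_0),\qquad\zeta_Y(m,e)=(-|m|,|e|),
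\]
whose values are ordered lexicographically. Neither vanishes on a nonzero dimension vector. For $\zeta$ either of these, $(V,s)$ is $\zeta$-stable if $\zeta<0$ on every nonzero subrepresentation of $V$, and $\zeta>0$ on every nonzero quotient in which $s$ vanishes.
\end{defn}

For fixed $d$ this is a generic King stability condition. There is thus a smooth moduli space $A^\zeta_d$ of dimension $e_0-\chi_\sQ(d,d)$, projective over the affine quotient. Up to a gauge transformation, $T$ acts by scaling the arrows $b^*$. Every oriented cycle contains such an arrow and $W$ is linear in them. Hence Proposition \ref{prop:hodge} applies whenever the critical locus $M^\zeta_d\subset A^\zeta_d$ is projective. This locus parametrizes stable framed $J$-modules. The Koszul resolution of $J$ identifies its virtual tangent class $T_A-\ka T_A^\vee$ with
\begin{equation}\label{eq:tvir}
\Theta(E)\coloneqq\chi(\CO,E)+\chi(E,\CO)-\chi(E,E),
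\end{equation}
where $\chi$ denotes the class of $\mathbf R\!\Hom$ in the equivariant $K$-theory of the moduli space. The virtual tangent class of a stable pair space is $\Theta(F)$.

\section{Stable Pairs as Framed Representations}

In this section we identify the critical loci $M^\zeta_d$. The stability condition $\zeta_Y$ gives stable pairs on the orbifold, while $\zeta_X$ gives stable pairs on $X$ to which a divisor has been added.

\begin{lemma}\label{lem:stable}
The $\zeta_Y$-stable framed $J$-modules are the $\Ga$-equivariant stable pairs on $Y$. The $\zeta_X$-stable ones are the equivariant maps $s\colon\CO_Y\to E$, where $E$ is a sheaf with proper support and $\coker s$ is zero-dimensional, such that
\begin{enumerate}
\item[(a)] every nonzero zero-dimensional subsheaf of $E$ has $\hgt>0$;
\item[(b)] every quotient of $\coker s$ has $\hgt\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
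A module, viewed as a complex $E$, is an extension in $J$-mod of $\CH^0(E)$ by $\CH^{-1}(E)[1]$. The sheaf $\CH^{-1}(E)$ has no sections, so the second module has $|m|<0$ unless it vanishes. A stable module is therefore a sheaf. The sheaf cokernel of $s$ is a quotient module, so it has rank zero.

Conversely, let $E$ be a sheaf with a section whose cokernel is zero-dimensional. It is a module, because $\CO_Y$ and $\CO_Y(-1)$ have no higher cohomology. Its submodules are sheaves, so they have $|m|\ge0$, with equality exactly for the zero-dimensional subsheaves. A quotient module in which $s$ vanishes has zero-dimensional $\CH^0$. It thus has $|m|\le0$, with equality exactly for the quotient sheaves of $\coker s$. Finally, on a nonzero zero-dimensional sheaf $\zeta_Y$ is always positive, while $\zeta_X$ is positive if and only if $\hgt\le0$.
\end{proof}

Fix a strictly dominant element of the root lattice of $G$. We say $\ga=\sum_{i\ge1}\ga_i\al_i$ is \emph{large} if it is a sufficiently large multiple of this element. The divisor $D=\sum\ga_iD_i$ is effective, and $-D$ is $\pi$-ample. Let $w$ be the translation by $-\ga$ in the affine Weyl group, so
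\[
we=e+(\ga,e)\de,\qquad w\La_0=\La_0-\ga-\tfrac12(\ga,\ga)\de.
\]
By Riemann-Roch on $\Sigma$, the class of $\Phi(\CO_D)$ is $(\La_0-w\La_0,e^D)$ for some $e^D\in\BZ^I$.

Given a pair in $P_{n,e}$, let $\CE$ be the pushout of $\CO_X\leftarrow\CO_X(-D)\to F(-D)$. It comes with a section $s$ and an exact sequence
\begin{equation}\label{eq:pushout}
0\to F(-D)\to\CE\xrightarrow{\ \phi\ }\CO_D\to0.
\end{equation}
By \eqref{eq:DF} the class of $\Phi(\CE)$ is
\begin{equation}\label{eq:class}
d=(v,\ e^D+we),\qquad\text{where }\La_0-v=w(\La_0-n\de).
\end{equation}

\begin{thm}\label{thm:pairs}
Fix $n$ and $e$, and let $\ga$ be large. Then $F\mapsto\Phi(\CE)$ defines a $T$-equivariant isomorphism $P_{n,e}\cong M^{\zeta_X}_d$ preserving virtual tangent classes. In particular $\langle P_{n,e}\rangle=\langle M_d^{\zeta_X}\rangle$.
\end{thm}

\begin{proof}
Let $\CI$ and $K$ be the kernel and cokernel of $\CO_X\to F$. By boundedness and relative Serre vanishing, we may assume that $\Phi(\CI(-D))$ and $\Phi(F(-D))$ are sheaves for all pairs in $P_{n,e}$. We may also assume that $H^1(\Sigma,R\otimes\CI_Z(-D))=0$ for all $Z\in\Hilb^n(\Sigma)$.

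\emph{The image is stable.} The complex $E=\Phi(\CE)$ is a sheaf, and $\coker\Phi(s)=\Phi(K)$ is zero-dimensional. If $E'$ is a quotient of $\Phi(K)$, then $\CH^0(\Phi^{-1}E')$ is a quotient of $K$, so (b) follows from \eqref{eq:height}. If $E'\subset E$ is nonzero and zero-dimensional, then $\CH^{-1}(\Phi^{-1}E')$ injects into $\CH^{-1}(\CE)=0$. So $\Phi^{-1}E'$ is a sheaf with a nonzero map to $\CE$. As $\CE$ has no zero-dimensional subsheaves, $\Phi^{-1}E'$ has dimension one, and (a) follows. The construction works in families, giving a morphism $P_{n,e}\to M_d^{\zeta_X}$.

\emph{The morphism is bijective.} First consider a fiber over $\BP^1$. The equivariant quotients of $\BC[U]$ with multiplicities $v$ form a Nakajima quiver variety. It is smooth, connected \cite{CB}, and of dimension $2v_0-(v,v)=2n$. The assignment $Z\mapsto\Phi(\CO_\Sigma/\CI_Z(-D))$ is an injective morphism from $\Hilb^n(\Sigma)$ to this variety. It is proper, since its composition with the Hilbert-Chow map is. It is therefore surjective.

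Now let $(E,s)$ be a point of $M_d^{\zeta_X}$ and put $\CE=\Phi^{-1}E$. By the previous paragraph, $\CE$ restricts to some $\CO_\Sigma/\CI_Z(-D)$ on a general fiber. So $\CH^{-1}(\CE)$ is supported on finitely many fibers. If it were nonzero, \eqref{eq:perverse} and \eqref{eq:height} would give a zero-dimensional subsheaf of $E$ of negative height. Thus $\CE$ is a sheaf. It has no zero-dimensional subsheaf, as this would give a subsheaf of $E$ of height zero. Let $K$ be the cokernel of $s\colon\CO_X\to\CE$. Since $\Phi(\operatorname{im}s)$ is a sheaf, $\Phi(K)$ is a quotient of $\coker\Phi(s)$. By (b) and \eqref{eq:height}, $K$ is zero-dimensional.

Write $\ker s=\CI(-D')$, where $D'$ is an effective divisor and $\CO_X/\CI$ has dimension at most one. As $D'$ is proper it is a combination of the $D_i$, and restricting to a general fiber shows that $D'=D$. Off the finite support of $K$ we have $\CE=\CO_X/\CI(-D)$, which maps onto $\CO_D$. Since $\CO_D$ has depth two, this map extends uniquely to $\phi\colon\CE\to\CO_D$. Its kernel is an extension of $K$ by $(\CO_X/\CI)(-D)$ with no zero-dimensional subsheaves. Hence $\ker\phi=F(-D)$ for a stable pair $F$, and $\CE$ is the corresponding pushout. This pair is unique, and it lies in $P_{n,e}$ by \eqref{eq:class}.

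\emph{The morphism is \'etale.} Let $B$ be a local Artinian scheme. A deformation of $(E,s)$ over $B$ is the same as a $B$-flat sheaf $\CE_B$ with a section $s_B$ deforming $(\CE,s)$. The determinant of $\CE_B$ defines a relative Cartier divisor $\operatorname{Div}\CE_B$ deforming $D$ \cite{KM}. We have $H^0(\CO_D(D))=0$, because $H^0(\Sigma,\CO(D))=H^0(\Sigma,\CO)$ and $H^1(\Sigma,\CO)=0$. Therefore $\operatorname{Div}\CE_B=D\times B$.

Off the support of $F$, the section $s_B$ presents $\CE_B$ as the structure sheaf of a relative Cartier divisor, which must then be $D\times B$. The map $\ker s_B\to\CO_{D\times B}$ thus vanishes off a curve, and so it vanishes. As above, depth gives a unique surjection $\phi_B\colon\CE_B\to\CO_{D\times B}$ taking $s_B$ to $1$. Its kernel is flat, and defines the unique deformation of the stable pair with pushout $\CE_B$. So our morphism is \'etale and bijective, hence an isomorphism.

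\emph{Virtual tangent classes.} The equivalence $\Phi$ preserves \eqref{eq:tvir}. Expanding with \eqref{eq:pushout} gives $\Theta(\CE)=\Theta(F)+\Theta(\CO_D)$. The last term is $\chi(\CO_X,\CO_D)+\chi(\CO_D,\CO_X(-D))$, which vanishes because $\mathbf R\mathcal Hom(\CO_D,\CO_X(-D))=\CO_D[-1]$.
\end{proof}

\section{Wall-Crossing and the $Q$-System}

We now compute the invariants of the spaces $M_d^\zeta$ by counting points over a finite field. The method of dimensional reduction is standard \cite{KS}, and was applied to the conifold in \cite{MMNS}. Here it separates the count into a factor given by the $Q$-system and a factor given by the affine root system.

We work in the quantum torus with product $\bx^d\bx^{\tilde d}=t^{\langle d,\tilde d\rangle}\bx^{d+\tilde d}$, completed with respect to dimension vectors. Formula \eqref{eq:pairing} remains valid for framed representations if the framing vertex is given the class $(-\La_0,0)$. We write $\bx_\infty$ for the corresponding monomial.

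\begin{defn}
\textbf{(The Stable Limit)} Let $(t^2)_k=\prod_{s=1}^k(1-t^{2s})$, and for $N\in\BZ$ put
\[
\BE(x)=\sum_{k\ge0}\frac{(-tx)^k}{(t^2)_k},\qquad \BE_N=\prod_{i\in I}\BE(\bx^{(\al_i,N\al_i)}),\qquad\fB=\cdots\BE_3\BE_2\BE_1.
\]
The factors of $\BE_N$ commute. We define
\[
S=\fB\,\bx_\infty\,\fB^{-1}=\sum_{v,e}S_{v,e}\,\bx^{(v-\La_0,e)},\qquad S_v=\sum_eS_{v,e}z^e.
\]
\end{defn}

\begin{remark}
One step of the $Q$-system mutates $\sQ$ at the vertices $i\in I$ and then interchanges $i$ with $i'$ \cite[Section 3]{Wil}. It takes the basis $(\al_i,\al_i)$, $(-\al_i,0)$ of $c$-vectors to its image under $(m,e)\mapsto(m,e+m)$. The $N$th step thus mutates along the $c$-vectors $(\al_i,N\al_i)$, and up to a monomial transformation its quantization is conjugation by $\BE_N$ \cite{FoG}. Since $\bx_\infty$ is dual to the vertex $0$, the series $S$ is the limit of the expansions of this cluster variable in successive seeds.
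\end{remark}

For $p\ge0$ let
\[
c_p(z)=\prod_{s=0}^{p-1}\frac1{(1-t^{2s-p}z)(1-t^{2s+2-p}z)},\qquad c_{-p}(z)=c_p(z)^{-1}.
\]

\begin{thm}\label{thm:wall}
Let $d=(v,e)$ and $\mu=\La_0-v$. Then $\langle M_d^{\zeta_Y}\rangle$ is the coefficient of $z^e$ in $S_v$. If $M_d^{\zeta_X}$ is projective, then $\langle M_d^{\zeta_X}\rangle$ is the coefficient of $z^e$ in
\[
Z_v\coloneqq S_v\prod_{\al\in\Delta_+}\prod_{j\ge0}c_{(\mu,\al+j\de)}(z^{\al+j\de}).
\]
\end{thm}

\begin{proof}
Let $\ell$ be a prime power, $t$ a square root of $\ell$, and $\psi$ a nontrivial additive character of $\BF_\ell$. To a representation $V$ of $\sQ$ over $\BF_\ell$ of dimension $d$, assign the weight
\[
t^{\chi_\sQ(d,d)}\,\psi(W(V))\,|\Aut V|^{-1}\,\bx^d.
\]
For a framed representation use $t^{\chi_\sQ(d,d)-e_0}$, the automorphisms fixing $s$, and the framed class. The function $W$ is additive in short exact sequences. By Riedtmann's formula, the total weight of filtrations with prescribed subquotients is then the product of their weights, with subobjects on the left.

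Let $\fA$ be the total weight of all unframed representations. Let $\fA_+$ be that of the representations whose nonzero quotients all have $\zeta>0$, and $\fA_-$ that of the representations whose nonzero subrepresentations all have $\zeta<0$. These two classes form a torsion pair, so $\fA=\fA_+\fA_-$. This is the unique factorization into series with constant term $1$ whose other terms have $\zeta>0$ and $\zeta<0$, respectively. Likewise, a framed representation has a unique filtration whose subquotients are torsion, stable framed, and torsion-free. If $Z$ is the total weight of the stable framed representations, then $\fA\bx_\infty=\fA_+Z\fA_-$, so
\[
Z=\fA_-\,\bx_\infty\,\fA_-^{-1}.
\]

By Lemma \ref{lem:factor} below, $\fA_-=\fB$ when $\zeta=\zeta_Y$. The positive affine roots of positive height are the $\al+j\de$ with $\al\in\Delta_+$ and $j\ge0$. So when $\zeta=\zeta_X$ we have
\[
\fA_-=\prod_{\al\in\Delta_+}\prod_{j\ge0}\omega(\bx^{(0,\al+j\de)})\cdot\fB,\qquad\omega(x)=\exp\sum_{k\ge1}\frac{t^{2k}+1}{t^{2k}-1}\,\frac{x^k}k.
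\]
By \eqref{eq:pairing}, conjugation by $\omega(\bx^{(0,\be)})$ multiplies $S_v$ by $\omega(t^pz^\be)/\omega(t^{-p}z^\be)=c_p(z^\be)$, where $p=(\mu,\be)$. The coefficients of $Z$ are thus the ones in the statement.

On the other hand, write $A=A^\zeta_d$. Its contribution to $Z$ is $t^{-\dim A}(|A_0(\BF_\ell)|-|A_1(\BF_\ell)|)$. We have shown that this difference of point counts is a fixed rational function of $\ell$. Being integer-valued, it is a polynomial. By Katz's theorem \cite{Katz} this polynomial is $\chi_y(A_0)-\chi_y(A_1)$, and we conclude by Proposition \ref{prop:hodge}. For $\zeta_Y$ the required projectivity follows from Lemma \ref{lem:stable}.
\end{proof}

\begin{lemma}\label{lem:factor}
We have $\fA=\fB^-\,\fW\,\fB$, where the nonconstant terms of $\fB^-$ have $|m|<0$ and
\[
\fW=\prod_\be\exp\sum_{k\ge1}\frac{\ell^k+1}{\ell^k-1}\,\mathsf A_\be(\ell^k)\,\frac{\bx^{(0,k\be)}}k.
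\]
The product is over the positive affine roots, and the Kac polynomial $\mathsf A_\be$ equals $1$ when $\be$ is real.
\end{lemma}

\begin{proof}
The maps $a_1,a_2$ at the node $i$ form a Kronecker module, which we view as the object $E_i=[V_{i'}\otimes\CO(-1)\to V_i\otimes\CO]$ of $D^b(\BP^1)$. For an edge $i\to j$, summing $\psi(W)$ over $b^*$ gives a factor $|\Hom(V_j,V_{i'})|$ and imposes $a_1ba_2=a_2ba_1$. The map $b\mapsto a_1ba_2-a_2ba_1$ is the differential of a complex computing $\Ext^*(E_i,E_j(-1))$. Hence
\begin{equation}\label{eq:reduced}
\fA=\sum_{(E_i)}\bx^d\prod_{i}\frac{t^{m_i^2}}{|\Aut E_i|}\prod_{i\to j}t^{\dim\Ext^*(E_i,E_j(-1))}.
\end{equation}

Order the indecomposable Kronecker modules in groups as follows:
\[
\CO\prec\CO(1)\prec\CO(2)\prec\cdots\prec\{\text{torsion sheaves}\}\prec\{\CO(k)[1]:k<0\}.
\]
If $E''\prec E'$, then $\Hom(E',E'')$, $\Ext^1(E'',E')$, $\Hom(E',E''(-1))$ and $\Ext^1(E'',E'(-1))$ all vanish. So the cross terms in \eqref{eq:reduced} are given by Euler characteristics. For collections $(E'_i)\succ(E''_i)$ of classes $d'$ and $d''$, a node $i$ contributes $2(m'_ie''_i-m''_ie'_i)$ to the exponent of $t$. An edge contributes $m''_ie'_j+m''_je'_i-m'_ie''_j-m'_je''_i$. These add up to $\langle d',d''\rangle$, so $\fA$ is the product in decreasing order of the contributions of the groups.

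The last group contributes $\fB^-$. Since $\Ext^*(\CO,\CO(-1))=0$ and $t^{k^2}/|GL_k(\BF_\ell)|=(-t)^k/(t^2)_k$, the bundle $\CO(N-1)$ contributes $\BE_N$. Torsion sheaves contribute
\[
\sum\bx^d\prod_{i\to j}|\Hom(E_i,E_j)|\prod_i|\Aut E_i|^{-1},
\]
which is a product over the closed points of $\BP^1$. By Hua's formula \cite{Hua}, the factor at a point of degree $a$ is
\[
\exp\sum_\be\sum_{k\ge1}\frac{\mathsf A_\be(\ell^{ak})}{\ell^{ak}-1}\,\frac{\bx^{(0,ak\be)}}k.
\]
The product of these is $\fW$, because $|\BP^1(\BF_{\ell^k})|=\ell^k+1$.
\end{proof}

\section{The Monopole Formula}

Theorem \ref{thm:pairs} involves $S_v$ for a vector $v$ which is far from $n\de$. In this section we write every $S_v$ as a monopole formula, and use this to move $v$ by the affine Weyl group. The formula generally diverges, so we first recall a method of summation from the theory of lattice points in polyhedra \cite{Law}.

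\begin{defn}
\textbf{(Regularized Sums)} A function $f$ from $\BZ^n$ to a field is summable if there is a difference operator $L$ with constant coefficients such that $Lf$ has finite support and $L1\ne0$. We then set $\rsum f=(\sum Lf)/(L1)$.
\end{defn}

This is independent of $L$, linear in $f$, and invariant under affine automorphisms of $\BZ^n$. If $f(\la,\nu)$ and all its slices $f(-,\nu)$ are summable, then
\begin{equation}\label{eq:fubini}
\rsum f=\rsum_\nu\rsum_\la f(\la,\nu),
\end{equation}
as one sees by applying $\rsum_\la$ to $Lf$.

For a finite nonempty interval of integers $c$, the hyperplanes $\la_a=\la_b$ and $\la_a=c$ divide $\BZ^n$ into finitely many cells. Each has the form $\la^0+\bigoplus_j\BN\epsilon_j$, where $\pm\epsilon_j$ is the indicator vector of a nonempty set of coordinates. Call $f$ \emph{piecewise geometric} if, for some interval and on each cell, translation by $\epsilon_j$ multiplies $f$ by a monomial in $t$ and the $z_i$ which is not a power of $t$. Such a function is summable. Its regularized sum agrees with the ordinary sum whenever the latter converges as a Laurent series in $z$ or in $t$.

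\begin{lemma}\label{lem:cutoff}
Let $f$ be piecewise geometric. Suppose that for all $N\ge N_0$ the sum $F(N)$ of $f$ over $\{\la:\text{all }\la_a>-N\}$ converges in $z$, and is a finite sum $f_0+\sum_{k\ge1}f_kg_k^{-N}$ with all $g_k\ne1$. Then $\rsum f=f_0$.
\end{lemma}

\begin{proof}
Let $\tilde f(\la,N)$ equal $f(\la)$ if $N=\max(N_0,1-\min_a\la_a)$, and zero otherwise. After enlarging the interval, this value of $N$ is affine on each cell, so $\tilde f$ and its slices are summable. Apply \eqref{eq:fubini} in both orders. Summing first over $N$ gives $\rsum f$. Summing first over $\la$ gives $F(N_0)+\rsum_{N>N_0}(F(N)-F(N-1))$. Each term $g_k^{-N}$ contributes zero to this expression.
\end{proof}

For $v\in\BN^I$ and $\la=(\la_{i,a})\in\prod_i\BZ^{v_i}$, put $z^\la=\prod_{i,a} z_i^{\la_{i,a}}$ and
\[
2\Delta(\la)=\sum_a|\la_{0,a}|+\sum_{i\to j}\sum_{a,b}|\la_{i,a}-\la_{j,b}|-2\sum_i\sum_{a<b}|\la_{i,a}-\la_{i,b}|.
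\]
If each sequence $\la_i$ is weakly decreasing, let $P(\la)$ be the product of the factors $(t^2)_k^{-1}$, where $k$ runs over the multiplicities of the values in each $\la_i$. Otherwise let $P(\la)=0$.

\begin{prop}\label{prop:monopole}
The series $S_v$ is the expansion of the rational function
\[
(-t)^{|v|}\rsum_\la z^\la t^{2\Delta(\la)}P(\la).
\]
For $v=n\de$ the sum converges in $\BZ[z_i^{\pm1}][[t]]$ to a series $H_n$, and $S_{n\de}=t^{nh}H_n$ as rational functions.
\end{prop}

\begin{proof}
The summand is piecewise geometric. For $N\ge0$, expand the dilogarithms in
\[
\cdots\BE_2\BE_1\,\bx_\infty\,\BE_0\BE_{-1}\cdots\BE_{1-N}.
\]
A term is specified by the multiset of classes $(\al_i,\la_{i,a}\al_i)$ appearing in it, and by \eqref{eq:pairing} multiplying these in order produces the power $t^{2\Delta(\la)}$. The component of rank $v$ is therefore $(-t)^{|v|}$ times the sum over all $\la>-N$.

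The same product equals $S\,\fB_N$, where $\fB_N=\cdots\BE_{2-N}\BE_{1-N}$ is the image of $\fB$ under the automorphism $\bx^{(m,e)}\mapsto\bx^{(m,e-Nm)}$. Its component of rank $v$ thus has the form
\[
\sum_{0\le m\le v}f_m\cdot\bigl(t^{(v-m-\La_0,m)}z^m\bigr)^{-N},
\]
with $f_m$ independent of $N$ and $f_0=S_v$. Lemma \ref{lem:cutoff} gives the first claim.

Now let $v=n\de$. If $\pm\epsilon$ is the indicator vector of a set with $m_i$ elements at the node $i$, then $2\Delta(\epsilon)=m_0-(m,v-m)=m_0+(m,m)$. This is positive for $m\ne0$, since $(m,m)=0$ only for multiples of $\de$. The sum therefore converges in $t$.
\end{proof}

The affine Weyl group acts on rational functions by $w(z^e)=z^{we}$. The next statement is a form of the duality between the gauge groups $U(k)$ and $U(f-k)$ with $f$ flavors; compare the Hall-Littlewood formulas of \cite{CHMZ}.

\begin{prop}\label{prop:reflection}
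If $p=(\La_0-v,\al_i)\ge0$, then $S_{v+p\al_i}=z_i^p\,c_p(z_i)\,s_i(S_v)$.
\end{prop}

\begin{proof}
Let $k=v_i$. Let $\nu$ be the list of the $\la_{j,b}$ with $j\sim i$, together with one more entry $0$ if $i=0$. It has $f=2k+p$ entries, and we write $\|\nu\|$ for their sum. With $\nu$ fixed, the sum over $\la_i$ in Proposition \ref{prop:monopole} is $F_k(\nu;z_i)$, where
\[
F_k(\nu;z)=(-t)^k\rsum_{\la\in\BZ^k}z^{\sum_a\la_a}\,t^{\sum_{a,b}|\la_a-\nu_b|-2\sum_{a<b}|\la_a-\la_b|}P(\la).
\]
Since $s_i(z_i)=z_i^{-1}$ and $s_i(z_j)=z_iz_j$ for $j\sim i$, by \eqref{eq:fubini} it suffices to prove
\begin{equation}\label{eq:duality}
F_{f-k}(\nu;z)=z^{p+\|\nu\|}\,c_p(z)\,F_k(\nu;z^{-1}).
\end{equation}

We may assume $t^2=\ell$ is a prime power. On $\BP^1$ over $\BF_\ell$ let $M=\bigoplus\CO(\nu_b)$ and $E=\bigoplus\CO(\la_a-1)$, and put $u=t^{-f}z$. The term of $F_k$ indexed by $\la$ is
\[
t^{k^2+k\|\nu\|}\,u^{\chi(E)}\,|\Hom(M,E)|\,/\,|\Aut E|.
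\]
Given a map $M\to E$, let $E'$ be the saturation of its image, $j$ the rank of $E'$, and $E''=E/E'$. The summands of $E'$ have degree at least $\min\nu_b$. So for large $N$, the condition $\la>-N$ holds for $E$ if and only if it holds for $E''$. The extensions of $E''$ by $E'$ are counted with weight $\ell^{-\chi(E'',E')}$. Twisting $E''$ by $\CO(-N)$, we see that the contribution of rank $j$ to the truncated sum is a constant multiple of $(\ell^ju)^{-N(k-j)}$. By Lemma \ref{lem:cutoff} only $j=k$ contributes to $F_k$.

Generically surjective maps $M\to E$ correspond to subsheaves $E^\vee\subset M^\vee$. The subsheaves of finite colength in a bundle of rank $k$ have the classical generating function
\[
\zeta_k(u)=\prod_{s=0}^{k-1}\frac1{(1-\ell^su)(1-\ell^{s+1}u)}.
\]
Grouping subsheaves by their saturations, we obtain
\[
F_k(\nu;z)=t^{k^2+k\|\nu\|}\,u^k\,\zeta_k(u)\sum_{L\subset M^\vee}u^{-\deg L},
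\]
where $L$ runs over the subbundles of rank $k$. The same holds with $f-k$ in place of $k$. Reversing the signs and the order of the $\la_a$ gives $F_k(\nu;z^{-1})=F_k(-\nu;z)$, which is thus a sum over the subbundles of rank $k$ in $M$. These are the annihilators $L^\perp$ of the subbundles $L$ of rank $f-k$ in $M^\vee$, and $\deg L^\perp=\deg L+\|\nu\|$. Therefore
\[
\frac{F_{f-k}(\nu;z)}{F_k(\nu;z^{-1})}=(t^fu)^{p+\|\nu\|}\,\frac{\zeta_{f-k}(u)}{\zeta_k(u)}=z^{p+\|\nu\|}c_p(z),
\]
which is \eqref{eq:duality}.
\end{proof}

Collecting factors according to their degree $p=a+b+1$ in $q$, the product in the introduction can be written as
\[
\Zp=\prod_{\al\in\Delta_+}\prod_{p\ge1}c_p(z^{\al+p\de}).
\]

\begin{thm}\label{thm:crc}
The coefficient of $\La^n$ in $\PT/\Zp$ is an expansion of the rational function $S_{n\de}$.
\end{thm}

\begin{proof}
Let $\ga$, $w$ and $v$ be as in \eqref{eq:class}, and put $\mu=\La_0-v$. Then $(\mu,\al+j\de)=j-(\ga,\al)$ for $\al\in\Delta_+$. The positive roots made negative by $w^{-1}$ are the $\al+j\de$ with $\al\in\Delta_+$ and $0\le j<(\ga,\al)$. As $\La_0-n\de$ is dominant, we may apply Proposition \ref{prop:reflection} along a reduced word for $w$. This gives
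\[
S_v=z^{e^*}\,w(S_{n\de})\prod_{\al\in\Delta_+}\prod_{0\le j<(\ga,\al)}c_{(\ga,\al)-j}(z^{\al+j\de}),
\]
where $e^*$ depends on $\ga$ but not on $n$. These factors cancel the factors of negative index in Theorem \ref{thm:wall}, leaving
\begin{equation}\label{eq:Zv}
Z_v=z^{e^*}\,w(S_{n\de})\,w(\Zp).
\end{equation}

By Theorems \ref{thm:pairs} and \ref{thm:wall}, for fixed $e$ and large $\ga$ the coefficient of $z^{e^D+we}$ in $Z_v$ is $\langle P_{n,e}\rangle$. Take first $n=0$ and $e=0$, so that $S_0=1$ and $P_{0,0}$ is a point. At $t=1$, every nonzero coefficient of $\Zp$ other than the constant term is at least $2$. Since $\langle P_{0,0}\rangle=1$, it follows that $e^*=e^D$ for large $\ga$.

For general $n$, write $S_{n\de}=g_1/g_2$ with $g_1,g_2$ Laurent polynomials. Multiply \eqref{eq:Zv} by $w(g_2)$ and compare the coefficients of $z^{e^D+we}$. Only finitely many coefficients of $Z_v$ are involved, so we may take $\ga$ large for all of them at once. We find that $g_2\sum_{\tilde e}\langle P_{n,\tilde e}\rangle z^{\tilde e}$ and $g_1\Zp$ have the same coefficient of $z^e$. As $e$ is arbitrary, they are equal.
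\end{proof}

\section{Instantons}

It remains to identify $H_n$ with the character of $\BC[\CM_n]$. The Coulomb branch of a framed quiver is obtained by gluing two copies of the unframed one, as in the work of Teleman \cite{Tel}. We observe that $\CM_n$ has the same description, coming from the two copies of $\BA^1\times\BC^*$ in $\BA^2$.

\begin{thm}\label{thm:main}
With $q_1=tq$ and $q_2=tq^{-1}$, we have $S_{n\de}=(q_1q_2)^{nh/2}\ch\BC[\CM_n]$ and $\PT=\Zp\,\Zi$. In particular, each coefficient of $\La^n$ in $\PT/\Zp$ is a rational function invariant under $q\mapsto q^{-1}$ and under the Weyl group of $G$.
\end{thm}

\begin{proof}
Combine Proposition \ref{prop:monopole} and Theorem \ref{thm:crc} with Proposition \ref{prop:instanton} below.
\end{proof}

Fix $v=n\de$. Let $\CA^0$ be the Coulomb branch algebra of the group $\prod GL(v_i)$ acting on $\bigoplus_{i\to j}\Hom(\BC^{v_i},\BC^{v_j})$, and let $\CA^1$ be the algebra obtained by adding the summand $\BC^{v_0}$. We use the following facts from \cite[Sections 2, 4, 5]{BFN1}.
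\begin{enumerate}
\item Both are subalgebras of the field of symmetric rational functions in variables $\xi_{i,a}$ and $u_{i,a}$, where $1\le a\le v_i$. They are free over the ring of symmetric polynomials in the $\xi_{i,a}$.
\item They coincide after inverting $\prod_a\xi_{0,a}$. Over the local ring $O$ at the generic point of the hyperplane $\xi_{0,1}=0$, they become respectively
\[
\bigoplus_\la O\,u^\la\qquad\text{and}\qquad\bigoplus_\la O\,\xi_{0,1}^{\max(0,-\la_{0,1})}u^\la.
\]
\item The character of $\CA^1$ is $H_n$, for a grading in which $\xi_{i,a}$ has weight $t^2$ and $u_{i,a}$ has weight $z_i$ times a power of $t$.
\end{enumerate}

Let $\oZ$ be the space of based maps of degree $v$ from $\BP^1$, with coordinate $\xi$, to the Kashiwara flag scheme of the affine group. By \cite{BFG} it is a smooth irreducible quasi-affine variety. It parametrizes $G$-bundles on $\BP^1_\xi\times\BP^1_x$ with a trivialization along $\{\xi=\infty\}\cup\{x=\infty\}$ and a Borel reduction along $\{x=0\}$. For $v=n\de$ the bundle has instanton number $n$ and the reduction has degree zero.

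A based map has polynomial Pl\"ucker coordinates $f_i(\xi)$ and $g_i(\xi)$ of weights $\La_i$ and $\La_i-\al_i$, with $f_i$ monic of degree $v_i$. Let $\xi_{i,a}$ be the roots of $f_i$ and put $\eta_{i,a}=g_i(\xi_{i,a})$. The roots of $f_0$ are the values of $\xi$ over which the $G$-bundle on $\BP^1_x$ is nontrivial.

\begin{lemma}\label{lem:unframed}
There is an isomorphism $\BC[\oZ]\cong\CA^0$ fixing the $\xi_{i,a}$, under which $\eta_{i,a}$ is $u_{i,a}$ times a product of differences of the $\xi_{j,b}$.
\end{lemma}

\begin{proof}
Let $\BA^v$ be the space of configurations $(\xi_{i,a})$, and $\BA^\bullet\subset\BA^v$ the complement of the pairwise intersections of diagonals. The proofs of \cite[Theorems 3.1 and 3.22]{BFN2} give such an isomorphism over $\BA^\bullet$. This step does not use the normality of the Uhlenbeck zastava space assumed there. Indeed, factorization reduces it to the degrees $\al_i$ and $\al_i+\al_j$, where based maps land in the flag variety of a finite-type Levi subgroup.

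The fibers of $\oZ\to\BA^v$ all have dimension $|v|$; this is \cite[Conjecture 2.27]{BFG}, proved for affine algebras in \cite[Section 15]{BFG}. So the preimage of $\BA^\bullet$ has complement of codimension at least two in the smooth variety $\oZ$, and has the same regular functions. Since $\CA^0$ is free over $\BC[\BA^v]$, it is also determined by its restriction to $\BA^\bullet$.
\end{proof}

\begin{lemma}\label{lem:charts}
There are open subsets $\CU_1,\CU_2\subset\CM_n$, each isomorphic to $\oZ$, whose union has complement of codimension at least two. In each of them $\CU_1\cap\CU_2$ is the locus where $\prod_a\xi_{0,a}\ne0$. The transition map multiplies $\eta_{0,a}$ by $\xi_{0,a}^{\pm1}$ and fixes the other coordinates.
\end{lemma}

\begin{proof}
Let $x,y$ be the coordinates on $\BA^2$ and put $\xi=xy$. The closure of $\BA^2$ in $\BP^1_x\times\BP^1_y\times\BP^1_\xi$ is the toric surface whose invariant curves form a hexagon of $(-1)$-curves. Two of them are the closures $L_1$ and $L_2$ of $\{x=0\}$ and $\{y=0\}$, and the other four form the boundary. A bundle which is trivial on a $(-1)$-curve descends uniquely along its contraction. We may therefore regard $\CM_n$ as the space of bundles on this surface trivialized along the boundary.

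Let $\CU_k$ be the locus of bundles trivial on $L_k$. Any given bundle is nontrivial on only finitely many of the lines $\{x=a\}$ and $\{y=b\}$. So the set of triples consisting of a bundle and two such lines has dimension at most $\dim\CM_n$. By translation this set is the product of $\BA^2$ with the complement of $\CU_1\cup\CU_2$, which gives the bound on codimension.

Contracting $L_1$ and the opposite side of the hexagon yields $\BP^1_\xi\times\BP^1_x$. This identifies $\CU_1$ with the space of bundles trivialized along $\{\xi=\infty\}$, $\{x=\infty\}$ and $\{x=0\}$. A Borel bundle of degree zero on $\BP^1$ has a unique trivialization extending a given one at $\infty$. So the trivialization along $\{x=0\}$ is equivalent to a Borel reduction of degree zero, and $\CU_1\cong\oZ$. In the same way $\CU_2\cong\oZ$, using the fiber coordinate $y^{-1}=x/\xi$ in place of $x$. In either chart the uncontracted axis is the fiber over $\xi=0$, so the overlap is given by $f_0(0)\ne0$.

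A point of the Kashiwara flag scheme is a bundle on $\BP^1$ with a flag at $0$ and a trivialization on the formal neighborhood of $\infty$. Over $\xi\ne0$, the two based maps attached to a point of $\CU_1\cap\CU_2$ come from the same family of bundles and flags. They differ by the loop rotation $x\mapsto x/\xi$, and by a change of formal trivialization which is the identity at $\infty$ and is regular for $\xi\ne0$. Both operations preserve the divisors of the $f_i$. The rotation multiplies $g_0/f_0$ by $\xi^{\pm1}$ and fixes the other $g_i/f_i$. The change of trivialization is pro-unipotent, and adds to $g_i/f_i$ a function regular for $\xi\ne0$. Taking residues at the $\xi_{i,a}$ gives the transition map.
\end{proof}

\begin{prop}\label{prop:instanton}
We have $\BC[\CM_n]\cong\CA^1$ and $\ch\BC[\CM_n]=H_n$.
\end{prop}

\begin{proof}
Let $\sigma$ be the substitution $u_{0,a}\mapsto\xi_{0,a}^{-1}u_{0,a}$. Since $\CM_n$ is smooth, the two lemmas give $\BC[\CM_n]=\CA^0\cap\sigma\CA^0$, after interchanging the charts if necessary. They also show that $\CA^0$ and $\sigma\CA^0$ coincide after inverting $\prod\xi_{0,a}$. By (2), the algebras $\CA^0\cap\sigma\CA^0$ and $\CA^1$ then agree at every prime of height one in $\BC[\BA^v]$. By (1), each is the intersection of these localizations, so they are equal.

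The maximal torus of $G$ and the rotations of $\BA^2$ preserving $\xi$ act on $\oZ$ as the affine Cartan subgroup. Thus $\eta_{i,a}$ has weight $z_i$ times a power of $t$, up to inverting all the $z_i$, while $\xi_{i,a}$ has weight $q_1q_2=t^2$. Let $N(e,k)$ be the coefficient of $z^et^k$ in $H_n$. The symmetry $\la\mapsto-\la$ gives $N(e,k)=N(-e,k)$. So by (3), the corresponding coefficient of $\ch\BC[\CM_n]$ is $N(e,k-c(e))$ for some linear function $c$.

The character $\ch\BC[\CM_n]$ is also invariant under $e\mapsto-e$, by the Chevalley involution of $G$ and the interchange of $x$ and $y$. Hence $N(e,k-c(e))=N(e,k+c(e))$ for all $k$. Since $N(e,k)=0$ for $k<0$, we must have $c(e)=0$ whenever $z^e$ occurs in $H_n$.
\end{proof}

\begin{example}
The space $\CM_1$ is the product of $\BA^2$ with the minimal nilpotent orbit. Let $\theta$ be the highest root and $\chi_{k\theta}$ the character of highest weight $k\theta$. Theorem \ref{thm:main} gives all refined invariants of degree one over $\BP^1$:
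\[
\frac1{\Zp}\sum_e\langle P_{1,e}\rangle z^e=\frac{t^h}{(1-tq)(1-tq^{-1})}\sum_{k\ge0}\chi_{k\theta}(Q)\,t^{2k},
\]
where the right side is summed to a rational function and then expanded in the $Q_i$ and $q$. In type $D_4$, the Weyl character formula shows that the sum over $k$ expands as $-(t^{-4}+t^{-6})Q^{2\theta}$ plus terms of higher order in the $Q_i$. Since $h=6$, the leading term of the right side is
\[
Q^{2\theta}\,\frac{(t+t^{-1})\,q}{(1-tq)(1-t^{-1}q)}.
\]
On the other hand, the central exceptional divisor of $X$ is $\BP^1\times\BP^1$, and by \eqref{eq:DF} its horizontal ruling has $\be=2\theta$. The stable pairs on these lines with Euler characteristic $k$ form $\BP^1\times\BP^{k-1}$. Its invariant is $(t+t^{-1})(t^{k-1}+t^{k-3}+\dots+t^{1-k})$, which is the coefficient of $Q^{2\theta}q^k$ above.
\end{example}

\end{document}
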